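\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\calE}{\mathcal E}
\newcommand{\dbar}{\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Free energy of determinantal gases]{On the free energy of determinantal gases in several complex variables and universality of the entropy term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the determinantal gas associated with a high power of an ample line bundle on a compact complex manifold, in an arbitrary $C^2$-smooth external potential. The leading term of the free energy was found by Berman and Boucksom. We find the next term, in every dimension. It consists of one half of the entropy of the equilibrium measure and an explicit energy. Nothing is assumed about the droplet, which may have gaps, outposts and singular boundary points.

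The result covers weighted polynomials in $\C^d$. It also shows that Donaldson's quantization of the Mabuchi energy remains valid for all metrics of bounded semipositive curvature.

The proof turns the complement of the droplet into a spectral outpost, in the sense of Ameur and Cronvall, and shows that few states feel this outpost. The main step is a bound on the number of small eigenvalues of the Kodaira Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

The free energy of a planar Coulomb gas at $\beta=2$ is governed to first order by the energy of the equilibrium measure, and to second order by one half of its entropy.

In higher dimensions the Vandermonde determinant does not factor into pair interactions, and the electrostatic methods used in the plane are not available. The first order term is nevertheless known in great generality, by a theorem of Berman and Boucksom \cite{BB}. The second order term is known when the potential is smooth and strictly plurisubharmonic on a compact manifold, so that the gas fills the whole space. To our knowledge it has remained open for general potentials, for which the gas condenses on a droplet with a free boundary.

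In this paper we determine that term for all $C^2$-smooth potentials. One step of our proof resembles the treatment of planar spectral gaps by Ameur and Cronvall \cite{AC}; the connection is explained in Section \ref{method}.

\subsection{Determinantal gases}\label{setup}
Let $X$ be a compact connected complex manifold of dimension $d$ and $L$ an ample line bundle on $X$. We write Hermitian metrics locally as $e^{-\vp}$ and call $\vp$ a \emph{weight}. Its curvature is $dd^c\vp$, where $dd^c=\frac i{2\pi}\partial\dbar$. We abbreviate plurisubharmonic to psh.

Fix a smooth weight $\vp_0$ on $L$ such that $\omega=dd^c\vp_0$ is a K\"ahler form. Put $dV=\omega^d/d!$ and $V=\int_XdV$, and let $\Ric\in c_1(X)$ be the Ricci form of $\omega$. Fix also a holomorphic line bundle $F$ with a smooth weight $\chi$. (Any other smooth volume form is accommodated by changing $\chi$.)

Let $\sigma_1,\dots,\sigma_N$ be a basis of $H^0(X,L^k\otimes F)$. The partition function in the external potential $\vp$, a continuous weight on $L$, is
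$$Z_k(\vp)=\int_{X^N}|\det(\sigma_i(x_j))|^2\prod_{j=1}^Ne^{-(k\vp+\chi)(x_j)}\,dV(x_j).$$
Quotients $Z_k(\vp)/Z_k(\vp_0)$ do not depend on the basis. See \cite{B14} for background on the corresponding point process.

The \emph{obstacle function} $\check\vp$ is the largest psh weight on $L$ which is $\le\vp$. We call $\vp$ \emph{admissible} if $\vp$ and $\check\vp$ are continuous and the currents $dd^c\vp$ and $dd^c\check\vp$ have bounded coefficients. There are two main classes of examples:
\begin{itemize}
\item every psh weight with bounded Laplacian is admissible, since then $\check\vp=\vp$;
\item every $C^2$-smooth weight is admissible, and $dd^c\check\vp$ is bounded in terms of $\|\vp-\vp_0\|_{C^2}$; see \cite{B09,DR,To}.
\end{itemize}

Write $\psi=\check\vp$. The \emph{equilibrium measure} is
$$\mu_\psi=(dd^c\psi)^d/d!=\rho\,dV.$$
It has mass $V$ and bounded density $\rho$, and its support is the \emph{droplet}. By \cite{BT},
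\begin{equation}\label{max}\rho=0\quad\text{a.e. on }\{\psi<\vp\}.\end{equation}
As in \cite{AC}, a part of the coincidence set $\{\psi=\vp\}$ which lies outside the droplet is called an \emph{outpost}.

\subsection{Expansion of the free energy}
For a closed real $(1,1)$-form $\theta$ we define
\begin{align*}
\calE(\psi)&=\frac1{(d+1)!}\sum_{j=0}^d\int_X(\psi-\vp_0)\,(dd^c\psi)^j\wedge\omega^{d-j},\\
\calE_\theta(\psi)&=\frac1{d!}\sum_{j=0}^{d-1}\int_X(\psi-\vp_0)\,\theta\wedge(dd^c\psi)^j\wedge\omega^{d-1-j},\\
\Ent(\psi)&=\int_X\rho\log\rho\,dV\qquad(0\log0=0).
\end{align*}
The following is our main result.

\begin{thm}\label{main}
Let $\vp$ be admissible, $\psi=\check\vp$ and $\theta=dd^c\chi+\frac12\Ric$. Then, as $k\to\infty$,
\begin{equation}\label{exp}
\log\frac{Z_k(\vp)}{Z_k(\vp_0)}=-k^{d+1}\calE(\psi)-k^d\Bigl(\frac12\Ent(\psi)+\calE_\theta(\psi)\Bigr)+o(k^d).
\end{equation}
Moreover, the left hand side equals $-k^{d+1}\calE(\psi)+O(k^d)$ uniformly when $\vp-\vp_0$ ranges over a bounded subset of $C^2(X)$.
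\end{thm}

\begin{rem}
There is no hypothesis on the topology of the droplet, on its boundary, or on the zeros of $\rho$. On the other hand, the proof gives no rate for the term $o(k^d)$.
\end{rem}

\subsection{Weighted polynomials}
Let $Q\in C^2(\C^d)$ be real-valued with $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$, and let $dA$ be Lebesgue measure divided by $\pi^d$. Using the $N=\binom{n+d-1}d$ monomials of degree less than $n$, put
$$Z_n(Q)=\int_{(\C^d)^N}|\det(z_j^\alpha)|^2\prod_{j=1}^Ne^{-nQ(z_j)}\,dA(z_j).$$
Let $\check Q$ be the largest psh minorant of $Q$ which is at most $\log(1+|z|^2)+O(1)$. Write $S^*=\{Q=\check Q\}$ and $\rho_Q=\det(\partial_j\dbar_lQ)$. The Robin function $r_Q(z)=\lim_{t\to\infty}(\check Q(tz)-\log|t|^2)$ is a weight on $\mathcal O(1)$ over $\PP^{d-1}$.

We compare with $Q_0=|z|^2$, for which $Z_n(Q_0)=N!\prod_{|\alpha|<n}\alpha!\,n^{-|\alpha|-d}$.

\begin{cor}\label{poly}
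As $n\to\infty$,
$$\log\frac{Z_n(Q)}{Z_n(Q_0)}=-n^{d+1}E-\frac{n^d}2\Bigl(\int_{S^*}\rho_Q\log\rho_Q\,dA+(d-1)E_\infty\Bigr)+o(n^d),$$
where
\begin{align*}
E&=\frac1{(d+1)!}\sum_{j=0}^d\int_{\C^d}(\check Q-\check Q_0)(dd^c\check Q)^j\wedge(dd^c\check Q_0)^{d-j},\\
E_\infty&=\frac1{d!}\sum_{j=0}^{d-1}\int_{\PP^{d-1}}(r_Q-r_{Q_0})(dd^cr_Q)^j\wedge(dd^cr_{Q_0})^{d-1-j}.
\end{align*}
\end{cor}

The contribution from the hyperplane at infinity is absent in the plane.

\subsection{The Mabuchi energy and Fekete points}
Take $F=K_X$ with the metric induced by $\omega$, and consider the adjoint version of Donaldson's functional \cite{Do},
$$\mathcal L_k(\psi)=-\frac V{kN}\log\frac{Z_k(\psi)}{Z_k(\vp_0)}.$$
The Mabuchi energy is given by the Chen--Tian formula \cite{Ch},
$$\mathcal M=\Ent-\calE_{\Ric}+\bar S\calE,\qquad \bar S=\frac1V\int_X\Ric\wedge\frac{\omega^{d-1}}{(d-1)!}.$$

\begin{cor}\label{mab}
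For every psh weight $\psi$ with bounded Laplacian,
$$\lim_{k\to\infty}2k\,(\mathcal L_k(\psi)-\calE(\psi))=\mathcal M(\psi).$$
\end{cor}

This class of weights contains the weak geodesics joining K\"ahler metrics, cf.\ \cite{BBe}.

Next take $F$ trivial and $\chi=0$. A \emph{Fekete configuration} is a point of $X^N$ which maximizes the integrand of $Z_k(\vp)$.

\begin{cor}\label{fek}
Let $\vp$ be $C^2$-smooth. For all large $k$, all Fekete configurations and all $f\in C^2(X)$,
$$\Bigl|\frac1N\sum_{j=1}^Nf(x_j)-\frac1V\int f\,d\mu_{\check\vp}\Bigr|\le C\|f\|_{C^2}\sqrt{\frac{\log k}k}.$$
\end{cor}

\subsection{Oscillations at the next order}
In general the expansion cannot be continued to order $n^{d-1}$. The reason is the bifurcation of norms which produces the Heine distribution in \cite{ACC,AC}.

Let $Q(z)=q(\log|z|^2)$ be as in Corollary \ref{poly}. Suppose that for some $\tau\in(0,1)$ the function $q(x)-\tau x$ has exactly two global minimum points $x_1<x_2$, both nondegenerate. Let $\varpi:\C^d\to[0,1]$ be smooth and radial, equal to $0$ near $\{\log|z|^2\le x_1\}$ and to $1$ near $\{\log|z|^2\ge x_2\}$. Put $Z_{n,s}=Z_n(Q-\frac sn\varpi)$.

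\begin{prop}\label{heine}
Let $b_l=\sqrt{q''(x_1)/q''(x_2)}\,e^{(l-n\tau)(x_2-x_1)}$. For fixed real $s$,
$$\frac1{n^{d-1}}\log\frac{Z_{n,s}Z_{n,-s}}{Z_{n,0}^2}=\frac{\tau^{d-1}}{(d-1)!}\log\prod_{l\in\Z}\frac{(1+e^sb_l)(1+e^{-s}b_l)}{(1+b_l)^2}+o(1).$$
If $\tau$ is irrational and $0<s<x_2-x_1$, this sequence is bounded and has no limit.
\end{prop}

\subsection{Outposts and small eigenvalues}\label{method}
Ameur and Cronvall approach a spectral gap by first studying an outpost. They perturb the potential at the outpost by a term of size $s/n$ and show that only a thin family of states responds. These states are found by correcting almost holomorphic functions with H\"ormander's estimate, the weight being an obstacle function.

Our first step resembles this. If $\vp$ is replaced by $\psi=\check\vp$, then the whole complement of the droplet becomes an outpost. Using the perturbations $\psi+\frac sk(\vp-\psi)$, we show that the replacement changes the free energy by $o(k^d)$. After that the free boundary plays no role.

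The price is that $dd^c\psi$ is discontinuous and degenerate, and we have no counterpart to the explicit quasi-polynomials of \cite{AC}. We therefore count the exceptional states instead of computing them. The free energy is an explicit integral minus an analytic torsion, and the states in question are the eigenforms of the Kodaira Laplacian with small eigenvalues. These are almost holomorphic. After a H\"ormander correction they obey a maximum principle on large balls, so their number is controlled by surface area rather than by volume. This is Theorem \ref{count}, the main new estimate.

\subsection{Comments}
For $d=1$ the expansion was predicted by Zabrodin and Wiegmann \cite{ZW}. The entropy term was established for all $\beta$ in \cite{LS,BBNY}, under regularity assumptions. Further terms are known for particular classes of potentials, see for instance \cite{BKS,ACC,BYY}. Our contribution concerns $d\ge2$.

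In that case the first term in \eqref{exp} is due to Berman and Boucksom \cite{BB}. Dinh, Ma and Nguy\^en \cite{DMN} improved the error $o(k^{d+1})$ by a small power of $k$, which does not reach the second term. Equidistribution of Fekete points was proved in \cite{BBW}. The optimal rate for positively curved weights is in \cite{LO}, while \cite{DMN} gives a small power for general weights, on more general sets than ours. For the edge behaviour in $\C^d$ with radial or tensorized potentials, see \cite{Mo}.

For smooth, positively curved weights, \eqref{exp} follows by integrating the Bergman kernel expansion, as in \cite{Do}. It is also equivalent to the torsion asymptotics of Bismut and Vasserot \cite{BV}, whose scheme we follow in Section \ref{sec:tor}. The relation between free energy and torsion is used in \cite{BB} at leading order and in \cite{KMMW} for quantum Hall states. Marinescu and Savale \cite{MS} treat the torsion on a Riemann surface when the curvature is smooth, semipositive and vanishes to finite order.

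Lemma \ref{morse} is Berman's local Morse inequality \cite{B09}. Lemma \ref{abp} adapts the Aleksandrov--Bakelman--Pucci argument, whose use in complex geometry goes back to Cheng and Yau, see \cite{Bl}. Bounding a dimension by imposing vanishing of jets is a classical device of Siegel.

\subsection{Plan of this paper}
In Section \ref{sec:out} we replace $\vp$ by a smoothed obstacle function. In Section \ref{sec:count} we count small eigenvalues, and in Section \ref{sec:tor} we deduce asymptotics for the torsion. Theorem \ref{main} is proved in Section \ref{sec:main}, the corollaries in Section \ref{sec:cor}, and Proposition \ref{heine} in Section \ref{sec:heine}.

\subsubsection*{Further notation}
$B(x,r)$ is a Euclidean ball and $B(r)=B(0,r)$. The integer $k$ is always large, and constants $C$ do not depend on it. For a continuous weight $\Phi$ on $L^k\otimes F$ we put $\|\sigma\|_\Phi^2=\int|\sigma|^2e^{-\Phi}dV$ and
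$$G(\Phi)=\log\det\bigl((\sigma_i,\sigma_j)_\Phi\bigr),\qquad B_\Phi(x)=\sup_{\sigma\ne0}\frac{|\sigma(x)|^2e^{-\Phi(x)}}{\|\sigma\|_\Phi^2}.$$
Then $Z_k(\vp)=N!\,e^{G(k\vp+\chi)}$, $\int B_\Phi\,dV=N=Vk^d+O(k^{d-1})$, and
\begin{equation}\label{der}\frac d{ds}G(\Phi+sf)=-\int_XfB_{\Phi+sf}\,dV.\end{equation}

\section{Reduction to an outpost potential}\label{sec:out}

Fix an admissible $\vp$ and write
$$\psi=\check\vp,\qquad g=\vp-\psi\ge0,\qquad\Psi_k=k\psi+\chi.$$
Since $\psi$ has bounded Laplacian, it is locally in $W^{2,p}$ for all $p<\infty$. Hence at almost every point it has a second order Taylor expansion, whose coefficients are its weak derivatives. We call these points \emph{regular}.

At a regular point $x$, let $a_1,\dots,a_d\ge0$ be the eigenvalues of $dd^c\psi$ with respect to $\omega$, so that $\rho(x)=a_1\cdots a_d$. We can choose coordinates centred at $x$ and holomorphic frames such that $\omega=dd^c|z|^2$ at $x$ and
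\begin{equation}\label{taylor}
\Psi_k(w/\sqrt k)\to\sum_ja_j|w_j|^2\quad\text{locally uniformly on }\C^d.
\end{equation}

\subsection{Pointwise estimates}

\begin{lem}\label{ddbar}
If $v$ is continuous on $B(2r)$ and $|\partial_j\dbar_lv|\le M$ for all $j,l$, then there is a pluriharmonic function $h$ with $|v-h|\le C_dMr^2$ on $B(r)$.
\end{lem}

\begin{proof}
Assume $r=M=1$. Radial mollification changes $v$ by $O(1)$, so we may suppose that $v$ is smooth near $\overline{B(3/2)}$. The Poincar\'e lemma gives a bounded real $1$-form $\beta$ with $d\beta=i\partial\dbar v$. Solve $\dbar u=\beta^{0,1}$ on $B(3/2)$ with $\|u\|_{L^2}\le C$. Then $h=v-2\operatorname{Im}u$ is pluriharmonic. The function $v-h$ has bounded $L^2$-norm and bounded Laplacian, so it is bounded on $B(1)$.
\end{proof}

\begin{lem}\label{decay}
For $0\le s\le k$ we have $B_{\Psi_k+sg}\le Ck^de^{-sg}$ on $X$.
\end{lem}

\begin{proof}
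The weight $\Phi=\Psi_k+sg$ has curvature $O(k)$. Let $\|\sigma\|_\Phi=1$. Lemma \ref{ddbar} with $r=k^{-1/2}$ and the mean value inequality give $|\sigma|^2e^{-\Phi}\le C_1k^d$. Thus $u=\log(|\sigma|^2/(C_1k^d))$ satisfies $u\le k\vp+\chi$.

Choose $A>0$ such that $A\vp_0-\chi$ is psh. Then $(u+A\vp_0-\chi)/(k+A)$ is a psh weight on $L$. It is at most $\vp+C/(k+A)$, hence at most $\psi+C/(k+A)$. This gives $u\le\Psi_k+C'$, as required.
\end{proof}

\begin{lem}\label{morse}
Let $x$ be regular, and let $f_k$ be continuous functions on $X$ such that $f_k(w/\sqrt k)$ converges locally uniformly to a constant. Then $\limsup k^{-d}B_{\Psi_k+f_k}(x)\le\rho(x)$.
\end{lem}

\begin{proof}
We may assume that the constant is $0$. By \eqref{taylor} and the mean value inequality on the polydisc $\{|w_j|<R\}$, we have, uniformly in the section $\sigma$,
$$k^d\|\sigma\|^2_{\Psi_k+f_k}\ge(1-o(1))\,|\sigma(x)|^2\prod_j\int_0^{R^2}e^{-a_jt}\,dt.$$
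Let $k\to\infty$ and then $R\to\infty$.
\end{proof}

\subsection{The contribution of the outpost}

\begin{lem}\label{outpost}
$G(k\vp+\chi)=G(\Psi_k)+o(k^d)$.
\end{lem}

\begin{proof}
Integrate \eqref{der} along $\Psi_k+sg$, $0\le s\le k$. For each $x$ with $g(x)>0$, substitute $t=sg(x)$. This gives
$$\frac{G(\Psi_k)-G(k\vp+\chi)}{k^d}=\int_{\{g>0\}}\int_0^{kg(x)}k^{-d}B_{\Psi_k+\frac t{g(x)}g}(x)\,dt\,dV(x).$$
The integrand is at most $Ce^{-t}$ by Lemma \ref{decay}. For almost every $x$ and every $t$ it tends to $0$, by Lemma \ref{morse} and \eqref{max}. Now apply dominated convergence.
\end{proof}

\subsection{Smoothing at the microscopic scale}
Fix a finite atlas of relatively compact charts. A sequence of smooth weights $\Phi_k=\Psi_k+e_k$ is a \emph{smoothing} of $\psi$ if
\begin{itemize}
\item[(S1)] $|e_k|\le C$;
\item[(S2)] $dd^c\Phi_k+\Ric\ge\omega$;
\item[(S3)] for each $m\ge0$, the derivatives of order $m$ of $\partial_j\dbar_l\Phi_k$ are $O(k^{1+m/2})$;
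\item[(S4)] at each regular point, $e_k(w/\sqrt k)$ converges locally uniformly to a constant.
\end{itemize}
By \eqref{taylor}, (S3), (S4) and interior estimates for the Laplacian, at a regular point we then have
\begin{equation}\label{smoothconv}
\Phi_k(w/\sqrt k)\to\sum_ja_j|w_j|^2+\text{const.}\quad\text{in }C^\infty_{\mathrm{loc}}(\C^d).
\end{equation}

\begin{lem}\label{smooth}
A smoothing exists, and it satisfies
$$G(\Phi_k)=G(\Psi_k)-k^d\int e_k\,d\mu_\psi+o(k^d).$$
\end{lem}

\begin{proof}
We use Richberg's gluing. Take finitely many coordinate balls $U_i'\Subset U_i$, each $U_i$ relatively compact in its chart, such that the $U_i'$ cover $X$. Let $\psi_i$ be the convolution of $\psi$, in the $i$th chart, with a radial mollifier at scale $k^{-1/2}$. This operation fixes pluriharmonic functions, so $\psi_i$ is a smooth psh weight near $\overline{U_i}$. As the Laplacian of $\psi$ is bounded, $0\le k(\psi_i-\psi)\le C_0$.

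Choose smooth functions $\beta_i\le0$, equal to $0$ on $U_i'$ and to $-C_0-3$ near $\partial U_i$. If the constant $A$ is large, then for $k\ge A$ each weight
$$\Phi_{k,i}=(k-A)\psi_i+A\vp_0+\chi+\beta_i$$
satisfies (S1)--(S3) on $U_i$.

Let $\Phi_k(x)$ be the regularized maximum, with parameter $1$, of those $\Phi_{k,i}(x)$ for which $x\in U_i$; see \cite[Lemma I.5.18]{De}. The regularized maximum is convex and nondecreasing, has bounded derivatives of every positive order, and commutes with adding a common constant. It differs from the maximum by at most $1$ and ignores arguments lying $2$ or more below the maximum. In particular the $i$th argument is ignored near $\partial U_i$. Hence $\Phi_k$ is a smooth weight satisfying (S1) and (S2).

For (S3) it suffices to show that the derivatives of order $m$ of $k(\psi_i-\psi_j)$ are $O(k^{m/2})$. On a ball of radius $C/\sqrt k$, Lemma \ref{ddbar} gives $k\psi=h+u$ with $h$ pluriharmonic and $u=O(1)$. So $k(\psi_i-\psi_j)$ is the difference of two mollifications of $u$, and the bound follows.

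At a regular point, \eqref{taylor} shows that $k(\psi_i-\psi)(w/\sqrt k)$ converges to the difference between a mollification of a quadratic form, by an even kernel, and the form itself. This difference is constant, which gives (S4).

Finally fix $s\in[0,1]$. The functions $k^{-d}B_{\Psi_k+se_k}$ are uniformly bounded, by (S1) and Lemma \ref{decay}. Their upper limit is at most $\rho$ a.e., by Lemma \ref{morse}, and their integrals tend to $V=\int\rho\,dV$. Hence they converge to $\rho$ in $L^1$. Integrating \eqref{der} over $s$ finishes the proof.
\end{proof}

\section{The number of small eigenvalues}\label{sec:count}

From now on $X$ carries the K\"ahler metric $k\omega$, normalized so that the forms $d\bar w_j$ are orthonormal at a point where $k\omega=dd^c|w|^2$. Let $\Phi_k$ be a smoothing. Denote by $\Box_q=\dbar\dbar^*+\dbar^*\dbar$ the Kodaira Laplacian on $(0,q)$-forms with values in $(L^k\otimes F,\Phi_k)$.

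\begin{thm}\label{count}
Let $\gamma=1/(8d+4)$. For $q\ge1$ and $0<\eta\le1$, the operator $\Box_q$ has at most $Ck^d\eta^\gamma$ eigenvalues in $[0,\eta]$.
\end{thm}

We first prove two local lemmas. In both, $R\ge10$ and $\Phi$ is a smooth psh function near $\overline{B(3R)}\subset\C^d$ whose complex Hessian is bounded by $M$. The smallest eigenvalue of this Hessian at $w$ is denoted $\lambda(w)$. Constants depend only on $d$ and $M$.

\subsection{A maximum principle}

\begin{lem}\label{abp}
If $h$ is holomorphic on $B(3R)$, then
$$\sup_{B(2R)}|h|^2e^{-\Phi}\le e\sup_{\partial B(2R)}|h|^2e^{-\Phi}+CR^{2d}\int_{B(2R)}\lambda|h|^2e^{-\Phi}\,dA.$$
\end{lem}

\begin{proof}
Let $U=\log|h|^2-\Phi$ and let $m$ be its maximum over $\overline{B(2R)}$. We may assume that $m$ is finite and that $U<m-1$ on the boundary.

Let $p\in\R^{2d}$ with $|p|<1/(4R)$, and let $y$ maximize $U(w)-p\cdot w$ over the closed ball. Then $U(y)\ge m-4R|p|>m-1$. So $y$ is an interior point, $U$ is smooth near $y$, and $\nabla U(y)=p$. Moreover $y$ belongs to
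$$\Gamma=\{w\in B(2R)\,;\,U(w)>m-1,\ D^2U(w)\le0\},$$
where $D^2$ is the real Hessian. Thus $\nabla U(\Gamma)$ contains a ball of radius $1/(4R)$.

On $\Gamma$ the complex Hessian of $-U$ equals that of $\Phi$, since $h\ne0$ there. Hence the nonnegative matrix $-D^2U$ has bounded trace, and its restriction to some complex line has trace $4\lambda$. It follows that $|\det D^2U|\le C\lambda$ on $\Gamma$. By the area formula,
$$cR^{-2d}\le\int_\Gamma|\det D^2U|\,dA\le C\int_\Gamma\lambda\,dA\le Ce^{1-m}\int_{B(2R)}\lambda|h|^2e^{-\Phi}\,dA.\qedhere$$
\end{proof}

\subsection{Correcting an almost holomorphic function}

\begin{lem}\label{local}
There is a subspace of $C^\infty(\overline{B(3R)})$, of codimension at most $CR^{2d-1/2}$, all of whose elements satisfy
$$\int_{B(R)}|f|^2e^{-\Phi}dA\le\int_{B(3R)}\Bigl(CR^{4d+2}\bigl(|\dbar f|^2+\lambda|f|^2\bigr)+\frac CR|f|^2\Bigr)e^{-\Phi}dA.$$
\end{lem}

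\begin{proof}
Norms are taken in $L^2(B(3R),e^{-\Phi}dA)$. Write $f=h+u$, where $h$ is the orthogonal projection of $f$ on the holomorphic functions. Then $\|h\|\le\|f\|$, and $u$ is the minimal solution of $\dbar u=\dbar f$. H\"ormander's estimate with the weight $\Phi+|w|^2/R^2$ gives
\begin{equation}\label{horm}\|u\|^2\le CR^2\|\dbar f\|^2.\end{equation}

Cover $\partial B(2R)$ by $O(R^{2d-1})$ unit balls with centres $y_i$ on that sphere. Let $\nu$ be the least integer with $4^\nu\ge R^{2d+1}$. Our subspace consists of those $f$ for which $h$ vanishes to order $\nu$ at every $y_i$. This amounts to $O(R^{2d-1}\log^dR)$ linear conditions.

By Lemma \ref{ddbar}, there is a holomorphic function $v$ on $B(y_i,3)$ with $\Phi=2\operatorname{Re}v+O(1)$. The Schwarz lemma and the mean value inequality, applied to $he^{-v}$, give
$$\sup_{B(y_i,1)}|h|^2e^{-\Phi}\le C4^{-\nu}\sup_{B(y_i,2)}|he^{-v}|^2\le CR^{-2d-1}\|h\|^2.$$
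Insert this in Lemma \ref{abp} and integrate over $B(R)$ to obtain
$$\int_{B(R)}|h|^2e^{-\Phi}dA\le\frac CR\|f\|^2+CR^{4d}\|\sqrt\lambda\,h\|^2.$$
Since $\|\sqrt\lambda\,h\|^2\le2\|\sqrt\lambda\,f\|^2+C\|u\|^2$, the lemma follows from \eqref{horm}.
\end{proof}

\subsection{Proof of Theorem \ref{count}}
Let $\lambda_k$ be the smallest eigenvalue of $dd^c\Phi_k+\Ric$ with respect to $k\omega$. By (S2) and (S3), $1/k\le\lambda_k\le C$. For a $(0,q)$-form $\alpha$ with $q\ge1$, the Bochner--Kodaira formula \cite[Section 1.4]{MM} gives
\begin{equation}\label{bk}
(\Box_q\alpha,\alpha)\ge\|\nabla^{0,1}\alpha\|^2+\|\sqrt{\lambda_k}\,\alpha\|^2.
\end{equation}
In particular there are no eigenvalues below $1/k$, and we may assume that $\eta\ge1/k$.

Since the metric is K\"ahler, it identifies $\Lambda^{0,q}T^*X$ with the holomorphic bundle $\Lambda^qT^{1,0}X$, and $\nabla^{0,1}$ with the $\dbar$-operator of that bundle. In a chart of our atlas put $w=\sqrt kz$ and $\Phi=\Phi_k-\log(dV/dA(z))$. As a function of $w$, $\Phi$ is psh with bounded complex Hessian, and $\lambda\asymp\lambda_k$. If $f_J$ are the components of $\alpha$ in the frame $\partial/\partial w_J$, then
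$$|\alpha|^2\asymp\sum_J|f_J|^2e^{-\Phi},\qquad|\nabla^{0,1}\alpha|^2\asymp\sum_J|\dbar_wf_J|^2e^{-\Phi},$$
with constants independent of $k$.

Let $10\le R\le k^{1/6}$. Cover $X$ by $O(k^dR^{-2d})$ balls of radius $R$ in the coordinates $w$, in such a way that the concentric balls of radius $3R$ lie in the charts and have bounded overlap. Apply Lemma \ref{local} to every component on every ball, and add. By \eqref{bk}, on a subspace of codimension at most $Ck^dR^{-1/2}$ we have
$$\|\alpha\|^2\le C_2R^{4d+2}(\Box_q\alpha,\alpha)+\frac{C_2}R\|\alpha\|^2,$$
where we may assume that $C_2\ge3$.

Choose $R=(4C_2\eta)^{-1/(4d+2)}$. Then $R\le k^{1/6}$, and $R\ge4C_2$ provided that $\eta\le\eta_0$, a positive constant. If $\alpha$ lies in the subspace and also in the span of the eigenforms with eigenvalue at most $\eta$, we get $\|\alpha\|^2\le\frac12\|\alpha\|^2$. Hence that span has dimension at most $Ck^dR^{-1/2}\le Ck^d\eta^\gamma$.

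For $\eta_0<\eta\le1$ it suffices to use the bound $\Tr e^{-\Box_q}\le Ck^d$, which is contained in the standard estimate \eqref{small} below. \qed

\section{Asymptotics for the analytic torsion}\label{sec:tor}

For large $k$ the higher cohomology of $L^k\otimes F$ vanishes. So $\Box_q$ is invertible for $q\ge1$, whatever the smooth weight $\Phi$. Using zeta-regularized determinants and the metric $k\omega$, put
$$T(\Phi)=\sum_{q=1}^d(-1)^qq\log\det\Box_q.$$

\begin{thm}\label{torsion}
If $\Phi_k$ is a smoothing of $\psi$, then
$$\lim_{k\to\infty}k^{-d}\,T(\Phi_k)=\frac12\Ent(\psi)-\frac d2V\log2\pi.$$
\end{thm}

\subsection{The heat kernel}
Let $p_{k,q}(t,x)$ be the trace of the kernel of $e^{-t\Box_q}$ at $(x,x)$, taken with respect to the volume form $k^ddV$. We need three facts.

\smallskip\noindent\emph{Small times.}
By (S3), the manifolds $(X,k\omega)$ and the bundles $(L^k\otimes F,\Phi_k)$ have bounded geometry, uniformly in $k$. Therefore
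\begin{equation}\label{small}
p_{k,q}(t,x)=\sum_{j=-d}^0c_{k,q,j}(x)\,t^j+O(t),\qquad(0<t\le1),
\end{equation}
where the coefficients and the $O$-constant are bounded uniformly in $k$ and $x$. Indeed, the usual parametrix \cite[Chapter 2]{BGV}, cut off at unit distance from the diagonal, has coefficients and error controlled by finitely many derivatives of the curvatures. Duhamel's formula then applies uniformly, because the heat kernel is dominated by $e^{Ct}$ times the scalar heat kernel.

\smallskip\noindent\emph{Fixed times.}
At a regular point $x$, for every $t>0$,
\begin{equation}\label{fixed}
p_{k,q}(t,x)\to\prod_{j=1}^d\frac{a_j}{1-e^{-ta_j}}\sum_{|J|=q}e^{-t\sum_{j\in J}a_j},
\end{equation}
where a factor with $a_j=0$ is read as $1/t$.

To see this, note that by \eqref{smoothconv} the coefficients of $\Box_q$ in the coordinates $w$ converge in $C^\infty_{\mathrm{loc}}$ to those of the Kodaira Laplacian $\Box^a$ of $\C^d$ with the weight $\sum a_j|w_j|^2$. This operator is essentially self-adjoint on test forms. Let $\alpha$ be a test form and $\zeta\notin\R$. The forms $(\Box_q-\zeta)^{-1}\alpha$ are bounded in $L^2$. Any weak local limit is an $L^2$-solution of $(\Box^a-\zeta)u=\alpha$, so it equals $(\Box^a-\zeta)^{-1}\alpha$. Hence the spectral measures of $\alpha$ converge, and the heat kernels converge as distributions. Elliptic estimates, applied to the uniformly bounded operators $\Box_q^me^{-t\Box_q}$, bound the kernels locally in $C^1$. So the convergence is pointwise.

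On forms $f\,d\bar w_J$, the operator $\Box^a$ acts as $\sum_j\dbar_j^*\dbar_j+\sum_{j\in J}a_j$. If $a_j>0$, the spectrum of $\dbar_j^*\dbar_j$ consists of the Landau levels $0,a_j,2a_j,\dots$, each with density $a_j$ with respect to $dA$. If $a_j=0$, its heat kernel equals $1/t$ on the diagonal. This proves \eqref{fixed}.

\smallskip\noindent\emph{Large times.}
For $q\ge1$,
\begin{equation}\label{large}
k^{-d}\Tr e^{-t\Box_q}\le Ct^{-\gamma},\qquad(t\ge1).
\end{equation}
For the eigenvalues in $[0,1]$ this follows from Theorem \ref{count} by an integration by parts. The remaining eigenvalues contribute at most $e^{1-t}\Tr e^{-\Box_q}\le Ck^de^{-t}$ to the trace.

\subsection{Proof of Theorem \ref{torsion}}
Suppose that $P(t)=\sum_{j=-d}^0c_jt^j+O(t)$ as $t\to0$ and $P(t)=O(t^{-\gamma})$ as $t\to\infty$. Put
$$I[P]=\int_0^1\Bigl(P(t)-\sum_{j=-d}^0c_jt^j\Bigr)\frac{dt}t+\int_1^\infty P(t)\frac{dt}t+\sum_{j=-d}^{-1}\frac{c_j}j-\Gamma'(1)c_0.$$
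If $P$ decays exponentially, $I[P]$ is the derivative at $s=0$ of the continuation of $\Gamma(s)^{-1}\int_0^\infty t^{s-1}P(t)\,dt$. By the definition of the determinants,
$$k^{-d}T(\Phi_k)=I[P_k],\qquad P_k(t)=\sum_{q=1}^d(-1)^{q+1}q\int_Xp_{k,q}(t,x)\,dV(x).$$
The same alternating sum of the limits in \eqref{fixed} equals
$$p_a(t)=\sum_{j=1}^d\frac{a_j}{e^{ta_j}-1}\prod_{l\ne j}a_l.$$

For fixed $t$ the functions $p_{k,q}$ are uniformly bounded, by \eqref{small} and monotonicity in $t$. So $P_k(t)\to\int_Xp_{a(x)}(t)\,dV(x)$. Since \eqref{small} is uniform and asymptotic expansions are unique, the coefficients of $P_k$ at $t=0$ converge to those of the limit. By \eqref{small} and \eqref{large}, dominated convergence applies to both integrals in $I[P_k]$. Using Fubini's theorem we conclude that
$$k^{-d}T(\Phi_k)\to\int_XI[p_{a(x)}]\,dV(x).$$

If all $a_j>0$, the Mellin transform above of $p_a$ equals $\rho\,\zeta(s)\sum_ja_j^{-s}$, where $\zeta$ is Riemann's function. As $\zeta(0)=-\frac12$ and $\zeta'(0)=-\frac12\log2\pi$, we get
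$$I[p_a]=\frac12\rho\log\rho-\frac d2\rho\log2\pi.$$
If some $a_j=0$, then $\rho=0$ and $p_a(t)=c/t$ for a constant $c$. Then $I[p_a]=c-c=0$, so the same formula holds. Integrating over $X$ finishes the proof. \qed

\section{Proof of Theorem \ref{main}}\label{sec:main}

We use the anomaly formula of Bismut, Gillet and Soul\'e \cite{BGS} (see also \cite[Section 5.5]{MM}) in the following case. Let $\Phi,\Phi'$ be smooth weights on a line bundle without higher cohomology, over a compact manifold with a fixed K\"ahler metric. Then
\begin{equation}\label{anom}
(G+T)(\Phi)-(G+T)(\Phi')=-\int_0^1\!\!\int_X(\Phi-\Phi')\,\Td\wedge\exp\bigl(dd^c(s\Phi+(1-s)\Phi')\bigr)\,ds,
\end{equation}
where $\Td=1+\frac12\Ric+\cdots$ is the Todd form. Neither $\Td$ nor the difference $G(\Phi)-G(\Phi')$ changes when $\omega$ is replaced by $k\omega$.

Take $\Phi=\Phi_k$ from Lemma \ref{smooth} and $\Phi'=k\vp_0+\chi$. The latter is a smoothing of $\vp_0$, and $\Ent(\vp_0)=0$. Hence Theorem \ref{torsion} gives
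\begin{equation}\label{Tdiff}T(\Phi_k)-T(k\vp_0+\chi)=\tfrac12k^d\Ent(\psi)+o(k^d).\end{equation}

Write $\Phi_k=k\psi^{(k)}+\chi$, so that $\psi^{(k)}=\psi+e_k/k$. The forms $dd^c\psi^{(k)}$ are uniformly bounded by (S3), and converge a.e.\ to $dd^c\psi$ by \eqref{smoothconv}. Expanding in powers of $k$, we see that the right hand side of \eqref{anom} equals
$$-k^{d+1}\calE(\psi^{(k)})-k^d\calE_\theta(\psi^{(k)})+O(k^{d-1}).$$
By dominated convergence, $\calE_\theta(\psi^{(k)})\to\calE_\theta(\psi)$. The cocycle identity for $\calE$, which extends from smooth weights to $W^{2,p}$ by approximation, gives
\begin{align*}
k\bigl(\calE(\psi^{(k)})-\calE(\psi)\bigr)&=\frac1{(d+1)!}\sum_{j=0}^d\int_Xe_k\,(dd^c\psi^{(k)})^j\wedge(dd^c\psi)^{d-j}\\
&=\int e_k\,d\mu_\psi+o(1).
\end{align*}
Together with \eqref{Tdiff}, this shows that
$$G(\Phi_k)-G(k\vp_0+\chi)=-k^{d+1}\calE(\psi)-k^d\Bigl(\tfrac12\Ent(\psi)+\calE_\theta(\psi)+\int e_k\,d\mu_\psi\Bigr)+o(k^d).$$
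By Lemmas \ref{outpost} and \ref{smooth}, $G(k\vp+\chi)=G(\Phi_k)+k^d\int e_k\,d\mu_\psi+o(k^d)$. The terms containing $e_k$ cancel, and \eqref{exp} follows.

The constants in Lemma \ref{decay}, (S1)--(S3), \eqref{small} and \eqref{large} depend on $\vp$ only through bounds for $\vp-\vp_0$, $dd^c\vp$ and $dd^c\psi$. These estimates alone bound every term above, except $k^{d+1}\calE(\psi)$, by $Ck^d$. This proves the uniform statement. \qed

\section{Proofs of the corollaries}\label{sec:cor}

\subsection{Proof of Corollary \ref{poly}}
Take $X=\PP^d$, $L=\mathcal O(1)$, $F=\mathcal O(-1)$, $k=n$ and $\vp_0=\log(1+|z|^2)$. Then $dV=e^{-(d+1)\vp_0}dA$ and $\Ric=(d+1)\omega$.

Choose $C_1$ with $\check Q\le\vp_0+C_1$, and a ball $D$ outside which $Q\ge\vp_0+C_1+1$. Let $\vp$ equal $Q$ on $D$, equal $\vp_0+C_1+1$ outside a larger ball, and be a convex combination of the two in between, formed with a smooth cutoff. This is a $C^2$-smooth weight on $L$ with $\check Q\le\vp\le Q$. So $\psi=\check\vp=\check Q$, and $\vp-\psi\ge1$ off $D$. The Hessians of $Q$ and $\check Q$ agree a.e.\ on $S^*$, so $\mu_\psi=\rho_Q\mathbf 1_{S^*}dA$.

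Let $\chi=-\vp_0+f$, where $f\in C^\infty(\PP^d)$ equals $-d\cdot\vp_0$ on $D$. Then $e^{-n\vp-\chi}dV=e^{-nQ}dA$ on $D$. By Lemma \ref{decay}, a polynomial of degree less than $n$ satisfies $|p|^2\le Cn^de^{n\check Q+\chi}\|p\|^2_{n\vp+\chi}$. So its squared norm over $\C^d\setminus D$, with respect to either measure, is $O(e^{-cn})\|p\|_{n\vp+\chi}^2$. Hence $\log Z_n(Q)=\log Z_n(\vp)+o(1)$.

We have $\theta=\frac{d-1}2\omega+dd^cf$, and integration by parts gives $\calE_{dd^cf}(\psi)=\int f\,(d\mu_\psi-dV)$. Let $H$ be the hyperplane at infinity and $\calE^H$ the functional $\calE$ of $H$. Regarding $\vp_0$ as an integrable function on $\PP^d$, we have $\omega=[H]+dd^c\vp_0$. Therefore
$$\calE_\omega(\psi)=\calE^H(r_Q)+\int\vp_0\,(d\mu_\psi-dV).$$
(This holds for smooth weights, and passes to the limit along $\psi^{(k)}$.) Finally,
$$\Ent(\psi)=\int(\log\rho_Q+(d+1)\vp_0)\,d\mu_\psi.$$
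In $\frac12\Ent+\calE_\theta$, the coefficient of $\int\vp_0\,d\mu_\psi$ is thus $\frac{d+1}2+\frac{d-1}2-d=0$.

Now apply Theorem \ref{main} to $Q$ and to $Q_0$, with the same $D$ and $\chi$, and subtract. Since $\rho_{Q_0}=1$, the cocycle identities for $\calE$ and $\calE^H$ give the result. \qed

\subsection{Proof of Corollary \ref{mab}}
Here $\theta=-\frac12\Ric$, and $N=Vk^d(1-\frac{\bar S}{2k}+O(k^{-2}))$ by the Riemann--Roch theorem. Theorem \ref{main} gives
$$\mathcal L_k=\Bigl(\calE+\frac{\Ent-\calE_{\Ric}}{2k}\Bigr)\Bigl(1+\frac{\bar S}{2k}\Bigr)+o(1/k)=\calE+\frac{\mathcal M}{2k}+o(1/k).\qed$$

\subsection{Proof of Corollary \ref{fek}}
We use the variational argument of \cite{BBW,DMN}. Choose the basis so that $Z_k(\vp_0)=N!$, and let $D_k(\vp)$ be the maximum of the integrand of $Z_k(\vp)$. Applying Lemma \ref{decay} in each variable gives $V^{-N}Z_k\le D_k\le(Ck^d)^NZ_k$.

Let $f$ be real with $\|f\|_{C^2}\le1$, and let $\psi_t$ be the obstacle function of $\vp+tf$. By Theorem \ref{main}, uniformly in $f$ and $|t|\le1$,
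$$\log D_k(\vp+tf)=-k^{d+1}\calE(\psi_t)+O(k^d\log k).$$
By the concavity of $\calE$ and \eqref{max},
$$\calE(\psi_t)-\calE(\psi_0)\ge\int(\psi_t-\psi_0)\,d\mu_{\psi_t}\ge t\int f\,d\mu_{\psi_t}\ge t\int f\,d\mu_{\psi_0}-Ct^2.$$
The last step is an integration by parts, using $|\psi_t-\psi_0|\le|t|$.

For a Fekete configuration, $\log D_k(\vp+tf)\ge\log D_k(\vp)-kt\sum_jf(x_j)$. Hence
$$t\Bigl(k^{-d}\sum_jf(x_j)-\int f\,d\mu_{\psi_0}\Bigr)\ge-Ct^2-C\frac{\log k}k.$$
Take $t=\pm\sqrt{(\log k)/k}$ and use $N=Vk^d+O(k^{d-1})$. \qed

\section{Bifurcation at a spectral gap}\label{sec:heine}

We prove Proposition \ref{heine}, following the planar computation in \cite{ACC,AC}. The monomials are orthogonal. Let $|\alpha|=j$, $l=j+d$ and $y=l-n\tau$. Up to a factor independent of $s$, the squared norm of $z^\alpha$ is
$$h_j(s)=\int_\R e^{yx}e^{-n(q(x)-\tau x)}e^{s\varpi}\,dx,\qquad(x=\log|z|^2).$$
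For bounded $y$ the integrand has two peaks, and Laplace's method gives
$$\frac{h_j(s)}{h_j(0)}=\frac{1+e^sb_l}{1+b_l}+o(1).$$

Choose $\eps>0$ such that $\varpi=0$ for $x\le x_1+2\eps$ and $\varpi=1$ for $x\ge x_2-2\eps$. For $y\le0$, compare the integral over $x\ge x_1+2\eps$ with the integral over $|x-x_1|\le\eps$. This gives $h_j(s)/h_j(0)=1+O(e^{-\eps|y|})$. In the same way $h_j(s)/h_j(0)=e^s(1+O(e^{-\eps y}))$ for $y\ge0$. Since the quotient always lies between $e^{-|s|}$ and $e^{|s|}$,
$$\log\frac{h_j(s)h_j(-s)}{h_j(0)^2}=O(e^{-\eps|y|}),$$
uniformly in $j$ and $n$.

The number of monomials of degree $j<n$ is $O(n^{d-1})$, and it is asymptotic to $(n\tau)^{d-1}/(d-1)!$ for bounded $y$. Summing over $j$ proves the formula.

The infinite product is a $1$-periodic meromorphic function of $n\tau$, positive on $\R$. If $0<s<x_2-x_1$, it has poles where some $b_l=-1$, so it is not constant. If $\tau$ is irrational, the numbers $n\tau$ are dense modulo $1$, and the sequence has no limit. \qed

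\end{document}
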